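\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\spin}{\mathrm{sp}}

\title{Long knots and an exotic diffeomorphism of the $4$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Diff(D^4)$, the group of boundary-fixing diffeomorphisms of the
$4$-disc, is not connected. Equivalently, $S^4$ has an orientation-preserving
diffeomorphism that is not smoothly isotopic to the identity. The main result is
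the construction of an epimorphism $\mu:\pi_0\Diff(D^4)\to\Z/2$. The invariant
$\mu$ is a secondary Stiefel--Whitney number of a closed $3$-manifold associated
to a pseudo-isotopy. A diffeomorphism with $\mu\neq0$ is obtained by spinning a
loop of long knots in $S^1\times\R^3$. Combined with known results on barbell
diffeomorphisms, this shows that Watanabe's theta graph diffeomorphism has order
exactly two.
\end{abstract}

\section{Introduction}

By Morlet's theorem \cite{BL}, the group $\Diff(D^n)$ of diffeomorphisms of the
$n$-disc which fix the boundary has the homotopy type of
$\Omega^{n+1}(PL_n/O_n)$. Budney \cite{Bud} exhibited such a loop space structure
by an action of little cubes, treating diffeomorphisms of discs and long knots
together. He closed with two further topics: $\Diff(D^4)$, about which almost
nothing was then known, and the spinning of families of long knots. Here we use
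the second to study the first.

The group $\pi_0\Diff(D^n)$ is trivial for $n\le3$, and for $n\ge5$ it is the
group $\Theta_{n+1}$ of homotopy spheres \cite{Cerf}. This paper concerns the
remaining dimension. In Theorem \ref{invariant} we construct a homomorphism
$$\mu:\pi_0\Diff(D^4)\to\Z/2,$$
and in Theorem \ref{onto} we prove that it is onto. These are the two main results.

The invariant is defined in Section \ref{secinv}. A diffeomorphism of $D^4$ is the
end of a pseudo-isotopy $\Phi$, which is unique up to isotopy. Up to a correction
near the diagonal, we consider the closed quadrilaterals in $\R^4\times\R$ whose
sides run alternately up vertical lines and up their preimages under $\Phi$, the
two vertical sides having equal length. They form a closed $3$-manifold $N$.
Ordering the two vertical sides defines a line bundle $\lambda$ on $N$, which is
stably isomorphic to $TN$. The horizontal displacement between the two sides is a
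nowhere-zero section of $\R^4\otimes\lambda$. A closed $4$-manifold whose tangent
bundle is stably a line bundle has $w_1^4=0$, and $\mu$ is the corresponding
secondary invariant of $N$.

In Section \ref{seconto} we compute $\mu$ on a pseudo-isotopy supported in a
neighbourhood of $S^1\vee S^2\subset\R^4$. Passing the circle once through the
sphere changes $\mu$ by a number that does not depend on the embedding. We
identify this number with a Dax invariant of a loop of long knots in
$S^1\times\R^3$, and use spinning to make it odd.

Several consequences are listed in Corollary \ref{consequences}. For example
$\pi_0\Diff^+(S^4)\ne0$, $\pi_5(PL_4/O_4)\neq0$, and the space of long knots
$\Emb(\R^3,\R^4)$ has non-trivial fundamental group. Corollary \ref{theta}
identifies our diffeomorphism with Watanabe's theta graph diffeomorphism.

Watanabe \cite{Wat} proved that $\Diff(D^4)$ is not contractible, by detecting
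higher rational homotopy groups. His construction also gives an element of
$\pi_0$, associated to the theta graph, which his rational invariants do not
detect. Budney and Gabai \cite{BG} introduced barbell diffeomorphisms and showed
that $\pi_0\Diff(S^1\times D^3)$ is infinitely generated. Gay and Hartman
\cite{Gay1,GH,Gay2} showed that the theta class has order at most two, and
Kosanovi\'c \cite{Kos} related these constructions to one another. These papers
leave open whether the theta class is trivial. Gabai, Gay and Hartman \cite{GGH}
defined an invariant of loops of $2$-spheres using finger and Whitney discs, and
announced that a sequel would use it to produce an exotic diffeomorphism of $S^4$.
I have not seen that sequel, and the argument here does not use their methods.

Several ingredients are classical. Difference maps on pairs of points are
Haefliger's \cite{Hae}. The manifold $N$ is an equivariant form of the geometric
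Hopf invariant \cite{BS}. Vertically aligned pairs of points were used by
Goodwillie \cite{Good} to compute the derivative of pseudo-isotopy theory. Our
example is modelled on the second Hatcher--Wagoner obstruction \cite{HW}, which
Igusa \cite{Igusa} and Singh \cite{Singh} realized in dimension four. One may
think of $\mu$ as a mod $2$ analogue of the theta invariant of Kontsevich and
Kuperberg--Thurston \cite{KT}. Beyond standard differential topology, the proofs
of the two main theorems use only the classical results quoted in
Proposition \ref{cerf}.

\section{An invariant of pseudo-isotopies}\label{secinv}

All manifolds and maps are smooth, and cohomology has coefficients in $\Z/2$. We
identify $\R^4$ with the quaternions and $S^3$ with the unit quaternions. We write
$\R^5=\R^4\times\R$ and $\n=(0,1)\in\R^5$.

\begin{defn}
Let $U$ be a $4$-manifold without boundary.
\begin{itemize}
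\item A \emph{pseudo-isotopy} of $U$ is a diffeomorphism $\Phi$ of $U\times\R$
which is the identity on $U\times(-\infty,0]$, has the form $\phi\times Id$ on
$U\times[1,\infty)$, and is the identity outside $K\times\R$ for some compact
$K\subset U$. We call $\phi$ the \emph{end} of $\Phi$, and say $\Phi$ is supported
in $K$.
\item $\C(U)$ is the group of pseudo-isotopies. An isotopy is a smooth path in
$\C(U)$ supported in a fixed compact set.
\item We always write $\Phi(p)=(g(p),h(p))\in U\times\R$. As $\Phi$ preserves
$U\times[0,1]$, we have $|h(x,s)-s|\le1$.
\item For an embedding $e:U\to\R^4$, we let $e_*\Phi\in\C(\R^4)$ be the conjugate
of $\Phi$ by $e\times Id$, extended by the identity.
\end{itemize}
\end{defn}

\begin{prop}\label{cerf}
Taking ends is an isomorphism $\pi_0\C(\R^4)\to\pi_0\Diff(D^4)$.
\end{prop}
\begin{proof}
The kernel is the image of $\pi_0\Diff(D^5)$, which is $\Theta_6$ by Cerf's theorem
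\cite{Cerf}. The cokernel is the group of twisted $5$-spheres, which is $\Theta_5$
by Smale's $h$-cobordism theorem. Both $\Theta_5$ and $\Theta_6$ are trivial
\cite{KM}.
\end{proof}

So it suffices to define $\mu$ on pseudo-isotopies. We begin with the
characteristic number. For a real line bundle $\lambda$, write $w=w_1(\lambda)$ and
$$E=\R^4\oplus(\R^4\otimes\lambda).$$

\begin{defn}\label{structure}
A \emph{structure} on a compact $k$-manifold $N$, for $k=3$ or $4$, consists of a
real line bundle $\lambda$, an isomorphism
$\psi:TN\oplus E\to\R^{k-1}\oplus\lambda\oplus E$, and a nowhere-zero section
$\gamma$ of $\R^4\otimes\lambda$.

Let $N$ be a closed $3$-manifold with a structure. Then $w(TN)=1+w$. Every closed
$3$-manifold has $w_2=w_1^2$, so $w^2=0$. Hence all Stiefel--Whitney numbers of
$(N,\lambda)$ vanish, and $N$ bounds a compact $4$-manifold $W$ over which
$\lambda$ extends \cite{CF}. Over $N$, the outward normal and $\psi$ identify
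$\R^3\oplus\lambda\oplus E$ with $TW\oplus E$. Let $\xi\in KO(W,N)$ be the
difference of these two bundles. Let $e(\gamma)\in H^4(W,N)$ be the Euler class of
$\R^4\otimes\lambda$ relative to $\gamma$. Define
\begin{equation}\label{mudef}
\mu(N,\psi,\gamma)=\Big\langle e(\gamma)+\sum_{i=1}^4w^{4-i}w_i(\xi),\,[W,N]\Big\rangle\in\Z/2 .
\end{equation}
\end{defn}

\begin{lem}\label{number}
The number $\mu(N,\psi,\gamma)$ does not depend on $W$. It is additive under
disjoint union and invariant under cobordism of manifolds with structure. If a map
$L:N\to S^3$ acts on both summands of $E$ by left multiplication, then
$$\mu\big(N,\,\psi\circ(Id\oplus L^{-1}),\,L\gamma\big)=\mu(N,\psi,\gamma)+\deg L \pmod 2.$$
\end{lem}
\begin{proof}
The right side of \eqref{mudef} is additive when manifolds are glued along boundary
components. (Reversing the normal changes the identification by a reflection of
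$\R^3$. This extends over $W$, so it does not change $\xi$.) On a closed
$4$-manifold $W$ the Euler class is $w^4$, so the class in \eqref{mudef} is the
degree four part of
$$w(\xi)(1+w)^{-1}=w(TW)^{-1}.$$
This vanishes, since $W$ immerses in $\R^7$. Thus $\mu$ is well-defined and
additive. On a cobordism with structure, $\xi$ and $e(\gamma)$ are both zero, which
gives cobordism invariance.

For the last claim, the change in $\mu$ is the value of \eqref{mudef} on
$N\times[0,1]$, with the old structure at one end and the new one at the other.
Identify the two ends to get $N\times S^1$. Then the Euler class becomes
$w_4(Q\otimes\lambda)$, and $\xi$ becomes $\pm(Q'-\R^4)\otimes(1+\lambda)$. Here $Q$
and $Q'$ are quaternionic line bundles clutched by $L^{\pm1}$. Each is pulled back
from the Hopf bundle by a map $N\times S^1\to S^4$ of mod $2$ degree $\deg L$. So
each has total Stiefel--Whitney class $1+q$, where $q\in H^4(N\times S^1)$
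evaluates to $\deg L$. As $w^4=0$ on $N\times S^1$, we get
$$w(Q\otimes\lambda)=w(Q'\otimes\lambda)=(1+w)^4+q=1+q.$$
Hence $w(\xi)=(1+q)^2=1$, and the Euler class is $q$.
\end{proof}

Next we produce a manifold with structure from a pseudo-isotopy. We describe a pair
of points $p=(x,m-r)$, $q=(y,m+r)$ of $U\times\R$ by the point $(x,y,m,r)$ of
$X=U\times U\times\R\times\R$. Exchanging $p$ and $q$ is the involution
$\sigma(x,y,m,r)=(y,x,m,-r)$.

\begin{defn}
\begin{itemize}
\item A \emph{Gauss function} on $U$ is a map $\gamma:U\times U\to\R^4$ with
$\gamma(y,x)=-\gamma(x,y)$, which vanishes exactly on the diagonal and is transverse
to zero there. Its derivative in $y$ along the diagonal is a framing of $U$. An
embedding $e:U\to\R^4$ gives the Gauss function $\gamma_e(x,y)=e(y)-e(x)$.
\item A \emph{difference map} on $U$ is a map $F=(G,H):X\to\R^4\times\R$ with
$F\sigma=-F$ and the following properties.
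\begin{enumerate}
\item[(D1)] $F$ vanishes exactly on $\{x=y,\ r=0\}$. The smooth function $a$ defined
by $F(x,x,m,r)=r\,a(x,m,r)$ is nowhere zero.
\item[(D2)] $rH>0$ when $|r|\ge2$.
\item[(D3)] For some compact $K\subset U$, the following holds wherever
$(x,y)\notin K\times K$ or $|m|\ge|r|+1$. If $x\ne y$ then $G\neq0$, and if $x=y$
then $a$ is a positive multiple of $\n$.
\end{enumerate}
\item For $\Phi\in\C(U)$ and a Gauss function $\gamma$, put
$$F_{\Phi,\gamma}(p,q)=\big(\gamma(g(p),g(q)),\ h(q)-h(p)\big).$$
\end{itemize}
\end{defn}

The map $F_{\Phi,\gamma}$ is a difference map. Condition (D1) holds because $\Phi$
is a diffeomorphism and $\gamma$ is transverse to zero, and (D2) holds because
$|H-2r|\le2$. For (D3), let $\Phi$ be supported in $K$, and note that when
$|m|\ge|r|+1$ the heights $m\pm r$ are both at least $1$ or both at most $0$.

\begin{defn}
\begin{itemize}
\item A map $F'=(G',H'):X\to\R^5$ is \emph{straight} if $F'\sigma=-F'$, it agrees
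with a difference map outside a compact subset of $X$, and it satisfies (D1) with
the last coordinate of $a$ everywhere positive.
\item An \emph{inversion} of $F'$ is a tuple $(x,y,m,r_1,r_2)$ with $r_1<r_2$ and
$$F'(x,y,m,r_1)\in\R_{\ge0}\,\n,\qquad F'(x,y,m,r_2)\in\R_{\le0}\,\n .$$
\end{itemize}
\end{defn}

\begin{lem}\label{compact}
The inversions of a straight map form a compact subset of
$$\widetilde O=\{(x,y,m,r_1,r_2): x\ne y,\ r_1<r_2\}.$$
The same holds for a smooth family of straight maps over a compact parameter space,
if the compact sets in the definitions can be chosen uniformly.
\end{lem}
\begin{proof}
No inversion has $x=y$. Indeed $H'(x,x,m,r)$ has the sign of $r$, which would force
$r_1\ge0\ge r_2$.

Choose a compact $K'\supset K$ and $\rho\ge2$ so that $F'$ agrees with a difference
map outside $K'\times K'\times(-\rho,\rho)^2$. By (D2), an inversion has
$-\rho<r_1<r_2<\rho$. By (D3) it then has $(x,y)\in K'\times K'$ and
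$|m|\le\rho+1$. It remains to see that a limit $(x,y,m,r_1,r_2)$ of inversions lies
in $\widetilde O$.

Suppose $x=y$ in the limit. Then $r_1\ge0\ge r_2$, so $r_1=r_2=0$. Along the
sequence, $H'$ at $r_2$ is at most $H'$ at $r_1$. By the mean value theorem
$\partial_rH'(x,x,m,0)\le0$, contrary to straightness. So $x\neq y$. Now $r_1=r_2$
would give $F'(x,y,m,r_1)=0$, contrary to (D1). The argument is unchanged in the
presence of parameters.
\end{proof}

Every difference map $F$ can be straightened, in a way that works in families. The
function $a$ is even in $r$, so $a/|a|=\hat a(x,m,r^2)$ for a smooth map
$\hat a:U\times\R\times[0,\infty)\to S^4$. Fix a smooth non-decreasing function
$\kappa:[0,\infty)\to[4,\infty)$ with $\kappa(u)=u$ for $u\ge5$. A path $v$ in $S^4$
determines a rotation taking its initial point to its final point: solve
$R'=(v'v^{T}-vv'^{T})R$, starting at the identity. Let $R(x,m,u)\in SO_5$ be the
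rotation determined by the path $\hat a(x,m,\cdot)$ from $u$ to $\kappa(u)$. It is
the identity if $u\ge5$. By (D3), it is also the identity if $x\notin K$ or
$|m|\ge4$.

Choose a Riemannian metric on $U$ and a small $\epsilon>0$. If
$d(x,y)<3\epsilon$ and $x,y$ are near $K$, let $z$ be their midpoint and put
$$\overline F(x,y,m,r)=R\big(z,\,m,\,r^2+d(x,y)^2/\epsilon^2\big)\,F(x,y,m,r).$$
Elsewhere put $\overline F=F$. The rotation here is smooth, $\sigma$-invariant, and
the identity outside a compact set. Also $\overline F(x,x,m,r)/r$ is a positive
multiple of $\hat a(x,m,\kappa(r^2))$, whose last coordinate is positive by (D2). So
$\overline F$ is straight.

\begin{defn}\label{Ndef}
Let $F$ be a difference map and $\gamma$ a Gauss function on $U$. The involution
$$(x,y,m,r_1,r_2)\longmapsto(y,x,m,-r_2,-r_1)$$
acts freely on $\widetilde O$ and preserves the inversions of any straight map. Let
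$O$ be the quotient, an $11$-manifold, and let $\lambda$ be the line bundle of this
double cover.
\begin{itemize}
\item Frame $U$ by $\gamma$. The tangent coordinates $dx+dy$, $dm$ and $dr_2-dr_1$
are invariant, while $dy-dx$ and $dr_1+dr_2$ change sign. This gives an isomorphism
$TO\cong\R^2\oplus\lambda\oplus E$.
\item For a straight map $F'$ write $G_i=G'(x,y,m,r_i)$. Then $G_1-G_2$ is invariant
and $G_1+G_2$ changes sign, so together they form a section of $E$ over $O$. The
image $N\subset O$ of the inversions is compact. It is open in the zero set of this
section, since $H'\neq0$ wherever $G'=0$ and $x\neq y$.
\item Take for $F'$ a small equivariant perturbation of $\overline F$, supported in
a compact subset of $\{x\neq y\}$, such that the section is transverse to zero along
$N$. This is possible by Sard's theorem, because $(x,y,m,r_1)$ and $(x,y,m,r_2)$ lie
in distinct free $\sigma$-orbits.
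\end{itemize}
Then $N$ is a closed $3$-manifold with normal bundle $E$. This gives an isomorphism
$\psi:TN\oplus E\to\R^2\oplus\lambda\oplus E$. The function $\gamma(x,y)$ is a
nowhere-zero section of $\R^4\otimes\lambda$ on all of $O$. Define
$$\mu(F,\gamma)=\mu(N,\psi,\gamma),\qquad \mu(\Phi,\gamma)=\mu(F_{\Phi,\gamma},\gamma).$$
\end{defn}

\begin{lem}\label{homotopy}
The number $\mu(F,\gamma)$ does not depend on the choices made. It is unchanged by a
smooth homotopy of the pair $(F,\gamma)$ for which $K$ can be kept fixed.
\end{lem}
\begin{proof}
Join the metrics and the values of $\epsilon$ by paths, straighten the whole family,
and perturb it relative to its ends. By Lemma \ref{compact}, the inversions form a
compact cobordism in $O\times[0,1]$. It has a structure exactly as in
Definition \ref{Ndef}, so Lemma \ref{number} applies.
\end{proof}

\begin{thm}\label{invariant}
The rule $\mu(\Phi)=\mu(\Phi,\gamma_{Id})$ defines a homomorphism
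$$\mu:\pi_0\Diff(D^4)\cong\pi_0\C(\R^4)\to\Z/2.$$
For $\Phi\in\C(U)$ and an embedding $e:U\to\R^4$, we have
$\mu(e_*\Phi)=\mu(\Phi,\gamma_e)$.
\end{thm}
\begin{proof}
Isotopy invariance is Lemma \ref{homotopy}. The straightening, the perturbation and
the inversions involve only points $x,y$ in a small neighbourhood of the support.
This gives the second statement.

Given two pseudo-isotopies of $\R^4$, shrink and translate them so that they are
supported in disjoint cubes. Their composite has no inversion with $x$ near one cube
and $y$ near the other, as $G\ne0$ there. So its $3$-manifold is the disjoint union
of theirs, and $\mu$ is additive.
\end{proof}

The next proposition is our means of computing $\mu$.

\begin{prop}\label{change}
Let $L:U\times U\to S^3$ satisfy $L(y,x)=L(x,y)$, with $L=1$ near the diagonal. Then
$$\mu(\Phi,L\gamma)=\mu(\Phi,\gamma)+\deg(L:N\to S^3),$$
where $N$ is the $3$-manifold of $(F_{\Phi,\gamma},\gamma)$.
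\end{prop}
\begin{proof}
The product $L\gamma$ is a Gauss function, and it gives the same framing as
$\gamma$. Write $F_{\Phi,\gamma}=(G,H)$ and $g_\tau(x,s)=g(x,\tau s)$. The maps
$$F_\tau=\big(L(g_\tau(p),g_\tau(q))\,G,\ H\big),\qquad \tau\in[0,1],$$
are difference maps. This is because multiplying $G$ by a $\sigma$-invariant unit
quaternion does not affect (D1)--(D3). We have $F_1=F_{\Phi,L\gamma}$ and
$F_0=(L(x,y)G,H)$. So $\mu(\Phi,L\gamma)=\mu(F_0,L\gamma)$ by Lemma \ref{homotopy}.

For small $\epsilon$, the straightening takes place where $L(x,y)=1$. So if $(G',H')$
is the perturbed straightening of $F_{\Phi,\gamma}$, we may take $(L(x,y)G',H')$ as
that of $F_0$. These two maps have the same inversions. The section of $E$ that cuts
them out is multiplied by $L$ in both summands. Now apply the last part of
Lemma \ref{number}.
\end{proof}

\section{The non-triviality of the invariant}\label{seconto}

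This section is devoted to the following theorem.

\begin{thm}\label{onto}
The homomorphism $\mu:\pi_0\Diff(D^4)\to\Z/2$ is onto.
\end{thm}

All counts below are modulo two, in the following sense. Suppose that a system of
$k$ equations on a $k$-manifold has a compact set $Z$ of solutions, which is open in
the set of all solutions and misses the boundary. The \emph{number} of points of $Z$
is the number of solutions near $Z$ of a small generic perturbation of the system.
Suppose instead that $Z$ is a compact open set of solutions on a $(k+1)$-manifold
with corners, and that it misses the corners. Then the numbers on the faces add to
zero, since a compact $1$-manifold has an even number of ends.

\begin{defn}
\begin{itemize}
\item $Y=\R^2\times(\R/\Z)$ and $M=\R\times Y$, with coordinates
$(x_1,x_2,x_3,x_4)$. The universal cover of $M$ is $\R^4$, with deck translation
$T=(0,0,0,1)$.
\item $\alpha=\R\times\{0\}$ is the standard long knot in $M$, and $U=M-\alpha$. We
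regard $\C(U)$ as a subgroup of $\C(M)$.
\item $A=\{x_2>0,\ x_3=x_4=0\}$ and $B=\{x_4=\frac12\}$. These are disjoint properly
embedded copies of $\R^2$ and $\R^3$ in $U$.
\item For $\Phi\in\C(U)$, let $c(\Phi)$ be the number of
$(x,y,m,r_1,r_2)\in A\times B\times\R^3$ with $r_1<r_2$ such that
\begin{align*}
g(y,m+r_1)&=g(x,m-r_1), & h(y,m+r_1)&>h(x,m-r_1),\\
g(y,m+r_2)&=g(x,m-r_2), & h(y,m+r_2)&<h(x,m-r_2).
\end{align*}
\end{itemize}
\end{defn}

For any Gauss function $\gamma$ and small $\epsilon$, straightening does not change
$F_{\Phi,\gamma}$ over $A\times B$. So $c(\Phi)$ counts the inversions of
$\overline F_{\Phi,\gamma}$ with $(x,y)\in A\times B$. By Lemma \ref{compact}, it is
well-defined and invariant under isotopy in $\C(U)$.

The proof of Theorem \ref{onto} has three steps. Lemma \ref{link} shows that $c$
measures the effect on $\mu$ of linking a circle with a sphere. Lemmas \ref{rev}
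and \ref{dax} express $c$ in terms of a loop of long knots. Lemma \ref{spinning}
produces the required loop.

\begin{lem}\label{link}
Let $e_0:M\to\R^4$ be an embedding. There is an open set $U_0\subset U$ and an
embedding $e_1:U_0\to\R^4$ with the following properties. Every element of $\C(U)$
is isotopic to one supported in $U_0$, and for $\Phi\in\C(U_0)$,
$$\mu(e_{1*}\Phi)=\mu(e_{0*}\Phi)+c(\Phi).$$
\end{lem}
\begin{proof}
Let $S\subset\{0\}\times Y$ be the sphere of radius $\frac14$ about the origin. Let
$\Sigma$ be the union of $S$ and the part of the circle $\{x_1=x_2=x_3=0\}$ outside
$S$. Then $U$ is an open regular neighbourhood of $\Sigma$. So by conjugating with an
isotopy of $U$, we can move the support of a pseudo-isotopy into any neighbourhood
of $\Sigma$. The plane $A$ meets $\Sigma$ in a single point $x_A\in S$. The
hyperplane $B$ meets $\Sigma$ only in the midpoint of the arc
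$J=\Sigma\cap\{|x_4-\frac12|\le\frac18\}$. Let $D\subset S$ be a small disc about
$x_A$.

Choose an isotopy $\omega_\tau$ of $\R^4$, fixed near the ends of $e_0(J)$, which
drags a finger of $e_0(J)$ once transversely through $e_0(S)$ at $e_0(x_A)$. We
require that the moving arc has no other intersection with $e_0(\Sigma-J)$. Let $U_0$
be a thin metric neighbourhood of $\Sigma$. Let $V_D$ and $V_J$ be its parts lying
over $D$ and $J$. Define $e_\tau:U_0\to\R^4$ to be $\omega_\tau e_0$ on $V_J$ and
$e_0$ elsewhere. If $U_0$ is thin enough, then every $e_\tau$ is an immersion, $e_1$
is an embedding, and all double points occur between $V_D$ and $V_J$. Put
$\gamma_\tau(x,y)=e_\tau(y)-e_\tau(x)$.

Take a slightly larger disc $D'$ and a slightly larger arc $J'$. Choose a symmetric
function $\chi:U_0\times U_0\to[0,1]$ which is $1$ on $V_D\times V_J$, and which is
supported in the interior of $V_{D'}\times V_{J'}$ and of its transpose. In
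particular $\chi=0$ near the diagonal. Write
$\gamma_\chi(x,y)=\gamma_{\chi(x,y)}(x,y)$. The off-diagonal zeros of all the
$\gamma_\tau$ lie where $\chi=1$, and $\gamma_1$ has none. So
$\gamma_{\tau+(1-\tau)\chi}$ is a homotopy of Gauss functions from $\gamma_\chi$ to
$\gamma_1$.

Off the diagonal, let $L$ be the unit quaternion in the direction of
$\gamma_\chi\gamma_0^{-1}$. It is symmetric and equals $1$ where $\chi=0$. The
function $\gamma_\chi$ is a positive multiple of $L\gamma_0$. By
Theorem \ref{invariant}, Lemma \ref{homotopy} and Proposition \ref{change},
$$\mu(e_{1*}\Phi)=\mu(\Phi,L\gamma_0)=\mu(e_{0*}\Phi)+\deg(L:N\to S^3).$$

Over the $3$-cell $D'\times J'$, the homotopy $\gamma_{\tau\chi}$ from $\gamma_0$ to
$\gamma_\chi$ is constant on the boundary and has exactly one zero, which is
transverse. So $L$ has degree $\pm1$ on this cell relative to its boundary. Now
$V_{D'}\times V_{J'}$ is the product of this cell with the contractible manifold
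$(A\cap U_0)\times(B\cap U_0)$. Hence, on the space of unordered pairs, $L$ pulls the
generator of $H^3(S^3)$ back to the class dual to $A\times B$. A point of $N$ over
this submanifold has exactly one lift to $\widetilde O$ with $x\in A$. Therefore the
degree of $L$ on $N$ is $c(\Phi)$.
\end{proof}

From now on we lift pseudo-isotopies of $M$ to $\R^4\times\R$, taking the lift which
is the identity at negative heights. We keep the notation $(g,h)$ for the lift. We
identify $\alpha$ and $A$ with their lifts in $\{x_4=0\}\subset\R^4$.

\begin{defn}
Let $\Phi\in\C(M)$ and let $k\ne0$ be an integer. A \emph{reversal of winding $k$} is
a triple $(x,s,t)$ with $s<t$ such that
$$g(x,t)=g(x,s)+kT,\qquad h(x,t)<h(x,s).$$
For $\Phi\in\C(U)$, let $b_k(\Phi)$ be the number of such triples with $x\in A$.
\end{defn}

The equation for $g$ rules out both $s=t$ and $h(x,t)=h(x,s)$. A reversal has $x$ in
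the support of $\Phi$, and $s,t\in[0,1]$. So the reversals over $A$ form a compact
open set of solutions, and $b_k$ is defined. It vanishes for large $|k|$, since
$g(x,s)-x$ is bounded.

\begin{lem}\label{rev}
For $\Phi\in\C(U)$ we have $c(\Phi)=\sum_{k\text{ odd}}b_k(\Phi)$.
\end{lem}
\begin{proof}
Consider the $5$-manifold $P=A\times\R\times[0,\infty)\times(0,\infty)$, with
coordinates $(x,s,u,v)$. Define $(y,t)\in\R^4\times\R$ as a function on $P$ by
$$\Phi(y,t)=\Phi(x,s)+u\,\n .$$
For $k\in\Z$, let $Z_k\subset P$ be the set where
\begin{equation}\label{Zk}
g(y,t+v)=g(x,s-v)+kT,\qquad h(y,t+v)\le h(x,s-v).
\end{equation}

We claim that over a compact set of values of $y_4$ not containing $k$, the set $Z_k$
is compact and the inequality is strict. Equality would give $y=x+kT$, hence $y_4=k$.
The inequalities $h(x,s)\le h(y,t)$ and $h(y,t+v)\le h(x,s-v)$ give
$-2\le t-s\le2-2v$. So $v\le2$ and $u\le4$. If $x$ is outside the support or $|s|$ is
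large, then $y=x$ and $t=s+u$, and the inequality in \eqref{Zk} fails. Finally, a
limit point with $v=0$ must have $k=0$ and $u=0$, so again $y_4=k$. This proves the
claim.

On the face $u=0$ we have $y=x$, so $y_4=0$. Hence for real $j\notin\{0,k\}$, the
number $n_k(j)$ of points of $Z_k$ with $y_4=j$ is defined, and it is locally constant
in $j$. It vanishes for large $|j|$. So it vanishes unless $j$ lies strictly between
$0$ and $k$. For $k\neq0$, the points of $Z_k$ on the face $u=0$ are exactly the
reversals $(x,s-v,s+v)$ of winding $k$. Counting the ends of
$Z_k\cap\{|y_4|\le\frac12\}$ gives
$$b_k(\Phi)=n_k(\tfrac12)+n_k(-\tfrac12).$$
Thus $n_k(j)=b_k(\Phi)$ for all $j$ strictly between $0$ and $k$.

Now take a solution of the system defining $c(\Phi)$. There is a unique lift of $y$
for which the first equation holds in $\R^4$, and it has $y_4\in\frac12+\Z$. The
second equation then holds up to a unique translation $kT$. With $y$ free to vary in
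$\R^4$, the first equation is transverse, and together with its inequality it cuts
out the interior of $P$. The identification is $s=m-r_1$, $t=m+r_1$, $v=r_2-r_1$.
Therefore
\[
c(\Phi)=\sum_{k}\ \sum_{j\in\frac12+\Z}n_k(j)=\sum_{k\neq0}|k|\,b_k(\Phi).\qedhere
\]
\end{proof}

Let $\Emb(\R,M)$ be the space of embeddings which agree with $\alpha$ outside a
compact set, based at $\alpha$. We recall the mod $2$ Dax invariant \cite{Dax,Gabai}.

\begin{defn}
Let $\ell=(\ell_\tau)$ be a based loop in $\Emb(\R,M)$, lifted to $\R^4$. Choose a
smooth family of maps $\ell_{s,\tau}:\R\to\R^4$, for $(s,\tau)\in[0,1]^2$, with
$\ell_{1,\tau}=\ell_\tau$. We require $\ell_{s,\tau}=\alpha$ outside a compact set, and
also when $s=0$ or $\tau\in\{0,1\}$. For $k\ne0$, let $d_k(\ell)$ be the number of
$(x,y,s,\tau)$ with $x<y$ and
$$\ell_{s,\tau}(y)=\ell_{s,\tau}(x)+kT.$$
Any two such families are linearly homotopic. So $d_k$ is a well-defined homomorphism
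$\pi_1\Emb(\R,M)\to\Z/2$.
\end{defn}

\begin{lem}\label{dax}
Let $\Phi_\tau=(g_\tau,h_\tau)$ be a path in $\C(M)$ from the identity to an element
$\Phi$ of $\C(U)$. Let $\ell_\tau$ be the restriction to $\alpha$ of the end of
$\Phi_\tau$. Then for $k>0$,
$$b_k(\Phi)+b_{-k}(\Phi)=d_k(\ell).$$
\end{lem}
\begin{proof}
The set $A\cup\alpha$ is a half-plane with boundary $\alpha$. Consider the reversals
of winding $\pm k$ of all the $\Phi_\tau$, with $x\in A\cup\alpha$. There are none at
$\tau=0$, and none with $\tau=1$ and $x\in\alpha$. Counting ends, $b_{\pm k}(\Phi)$ is
the number of reversals of winding $\pm k$ with $(x,\tau)\in\alpha\times[0,1]$.

Now consider the equation
$$g_\tau(y,t)=g_\tau(x,s)+kT$$
in the five variables $x\le y$ on $\alpha$, $s,t\in\R$ and $\tau\in[0,1]$. At a
solution we have $h_\tau(y,t)\ne h_\tau(x,s)$, since $y\neq x+kT$. Let $Z_1$ be the set
of solutions with $s\le t$ and $h_\tau(y,t)<h_\tau(x,s)$. Let $Z_2$ be the set of
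solutions with $s\ge t$ and $h_\tau(y,t)>h_\tau(x,s)$. In both cases $s,t\in[0,1]$, and
$x,y$ lie in the support. So $Z_1$ and $Z_2$ are compact. They miss the faces
$\tau=0,1$ and the corner where $x=y$ and $s=t$.

On the face $x=y$, the set $Z_1$ consists of the reversals of winding $k$, and $Z_2$
consists of the reversals of winding $-k$. On the face $s=t$, the sets $Z_1$ and $Z_2$
partition the set of all solutions. These are the points counted by $d_k(\ell)$, for
the family $\ell_{s,\tau}=g_\tau(\cdot,s)|_\alpha$. Counting the ends of $Z_1$ and
$Z_2$ gives the formula.
\end{proof}

\begin{lem}\label{spinning}
There is a path $\Phi_\tau$ as in Lemma \ref{dax} with $d_1(\ell)=1$ and
$d_k(\ell)=0$ for $k>1$.
\end{lem}
\begin{proof}
Push a finger of $\alpha$ once around the circle factor of $M$ until it touches
$\alpha$. This gives an immersed line with a single double point, at which the two
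tangents are independent. We arrange that its two parameters $x<y$ have lifts
differing by $+T$. Resolve the double point by moving one strand in the $2$-plane
normal to both tangents. The circle of resolutions, joined to $\alpha$ along the
finger move, is a based loop $\ell^+$. It bounds a disc of maps containing exactly one
double point, which is transverse. So $d_1(\ell^+)=1$ and all other $d_k(\ell^+)$
vanish.

Let $\varrho$ be the reflection of $M$ in the coordinate $x_1$, and put
$$\ell^-_\tau(x)=\varrho\,\ell^+_{1-\tau}(-x).$$
This exchanges the order of $x$ and $y$, so $d_k(\ell^-)=d_{-k}(\ell^+)$. Hence
$\ell=\ell^+\cdot(\ell^-)^{-1}$ has the required invariants. We take all loops to be
constant near their ends, and extend them to $\tau\in\R$.

Spinning a loop gives the long $2$-knot
$$\spin(\ell):\R^2\to M\times\R=\R^2\times Y,\qquad (x,\tau)\longmapsto(\ell_\tau(x),\tau).$$
Spinning takes homotopies to compactly supported isotopies, and it takes concatenation
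to stacking. Rotations of the $(x_1,\tau)$-plane about $(0,\frac12)$ act on long
$2$-knots by conjugation. The rotation by $\pi$ takes $\spin(\ell^+)$ to
$\spin(\ell^-)$, so these two knots are isotopic. Hence $\spin(\ell)$ is isotopic to
$\spin(\ell^-\cdot(\ell^-)^{-1})$, and so to the standard plane $\alpha\times\R$. After
compressing the last coordinate, the isotopy is supported in $M\times(0,1)$.

Consider the embeddings $(x,s)\mapsto(\ell_{\tau\beta(s)}(x),s)$, for $\tau\in[0,1]$.
Here $\beta:\R\to[0,1]$ is a smooth non-decreasing function which is $0$ for $s\le0$,
is $1$ for $s\ge1$, and is the identity on an interval outside which $\ell$ is
constant. These embeddings run from the standard plane to $\spin(\ell)$. Follow them by
the isotopy above. The result is a loop of embeddings $\alpha\times\R\to M\times\R$,
standard for $s\le0$ and of product form for $s\ge1$, whose end is $\ell$. By isotopy
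extension, it is the restriction of a path $\Phi_\tau$ in $\C(M)$ starting at the
identity.

The pseudo-isotopy $\Phi_1$ fixes $\alpha\times\R$ pointwise. Its normal derivative is
a map $\alpha\times\R\to GL_3(\R)$. This map is the identity for $s\le0$ and for large
$|x_1|$, and is independent of $s$ for $s\ge1$. Translating in $s$ deforms any such map
to the constant one. By uniqueness of tubular neighbourhoods we can therefore prolong
the path $\Phi_\tau$, keeping $\alpha\times\R$ fixed, until $\Phi_1$ is the identity on
the product of $\R$ with a neighbourhood of $\alpha$. Then $\Phi_1\in\C(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onto}]
Let $\Phi=\Phi_1\in\C(U)$ be given by Lemma \ref{spinning}. By Lemmas \ref{rev} and
\ref{dax},
$$c(\Phi)=\sum_{k>0\text{ odd}}\big(b_k(\Phi)+b_{-k}(\Phi)\big)=\sum_{k>0\text{ odd}}d_k(\ell)=1 .$$
Isotope $\Phi$ in $\C(U)$ so that it is supported in $U_0$. It is isotopic to the
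identity in $\C(M)$, and $e_0$ is defined on all of $M$. So $\mu(e_{0*}\Phi)=0$. By
Lemma \ref{link}, $\mu(e_{1*}\Phi)=1$.
\end{proof}

\begin{cor}\label{consequences}
\begin{enumerate}
\item Each of the groups $\pi_0\Diff^+(S^4)$, $\pi_5(PL_4/O_4)$ and
$\pi_1\Emb(\R^3,\R^4)$ maps onto $\Z/2$.
\item Every non-empty compact $4$-dimensional submanifold of $S^4$ has a
diffeomorphism, supported in a ball, with the following properties relative to the
boundary. It is smoothly pseudo-isotopic and topologically isotopic to the identity,
but it is not smoothly isotopic to the identity.
\end{enumerate}
\end{cor}
\begin{proof}
Each group in (1) is isomorphic to $\pi_0\Diff(D^4)$. For the first, this follows from
$\Diff^+(S^4)\simeq SO_5\times\Diff(D^4)$. For the second it is Morlet's theorem. For
the third, restrict diffeomorphisms to the equatorial $3$-disc. The fibre is
$\Diff(D^4)\times\Diff(D^4)$, and its inclusion induces addition on homotopy groups.

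For (2), place a diffeomorphism with $\mu\neq0$ in a ball in the submanifold. It is
pseudo-isotopic to the identity by Proposition \ref{cerf}, and topologically isotopic
to it by the Alexander trick. A smooth isotopy would extend over $S^4$, which is
impossible by the first isomorphism.
\end{proof}

To name our diffeomorphism we quote three results. The \emph{barbell diffeomorphism}
\cite{BG} is the diffeomorphism of the complement of two standard arcs in $D^4$ obtained
by extending the loop that spins one arc around the other. Its \emph{cuffs} are the
meridian spheres of the two arcs. The \emph{$(1,2)$-subgroup} of $\pi_0\Diff^+(S^4)$
consists of the classes arising from loops of attaching data for $5$-dimensional
$1$- and $2$-handles \cite{Gay1}.
\begin{itemize}
\item A barbell diffeomorphism implanted in $S^4$ with an unknotted cuff lies in the
$(1,2)$-subgroup \cite{BG2,Kos}.
\item The $(1,2)$-subgroup has order at most two \cite{GH}.
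\item It is generated by Watanabe's theta graph diffeomorphism \cite{Gay2}.
\end{itemize}

\begin{cor}\label{theta}
Watanabe's theta graph diffeomorphism is not isotopic to the identity. It generates a
direct summand $\Z/2$ of $\pi_0\Diff^+(S^4)$.
\end{cor}
\begin{proof}
The end of $\Phi$ is the diffeomorphism of $U$ obtained from $\ell$ by isotopy
extension. It is well-defined up to isotopy, since $\pi_2SO_3=0$. Up to conjugation by
the finger move, each of $\ell^\pm$ is supported in a ball which meets the knot in two
standard arcs, and it spins one arc around the other. So the end of $\Phi$ is a product
of two implanted barbell diffeomorphisms or their inverses. Their cuffs are meridian
spheres of $\alpha$, so are isotopic to $S$. The sphere $e_1(S)=e_0(S)$ bounds a
$3$-ball in $e_0(M)$, so it is unknotted. Thus the end of $e_{1*}\Phi$ lies in the
$(1,2)$-subgroup, and $\mu$ maps this subgroup isomorphically onto $\Z/2$. The subgroup
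is a direct summand because $\pi_0\Diff(D^4)$ is abelian.
\end{proof}

\section{Further questions}

We do not know whether $\mu$ is injective. Theorem \ref{onto} gives only a lower bound
for $\pi_0\Diff(D^4)$.

The definition of $\mu$ uses smoothness in an essential way only near the diagonal. This
suggests that $\mu$ factors through $\pi_5(Top_4/O_4)$, but we have not proved it.

Definition \ref{Ndef} applies to any $4$-manifold with a Gauss function. For which closed
$4$-manifolds does the theta graph diffeomorphism, placed in a ball, remain non-trivial?

Finally, it would be interesting to compare $\mu$ with the invariant of Gabai, Gay and
Hartman \cite{GGH}. A formula for $\mu$ in terms of finger and Whitney discs would allow
it to be evaluated on pseudo-isotopies built from $2$- and $3$-handles.

\end{document}
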